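\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newcommand{\paren}[1]{\left( #1 \right)}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Eis}{\mathrm{Eis}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
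\DeclareMathOperator{\den}{den}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{The Weyl law for genuine cusp forms on covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves the Weyl law for genuine cusp forms on the Brylinski-Deligne covers of any simply connected, almost simple, isotropic group over a number field.
The degree of the cover, the level and the $K$-type are arbitrary, the error term saves a power, and a Hecke operator may be inserted at polynomial cost.
It follows that the Satake parameters are equidistributed for the Plancherel measure of the cover.
For quasi-split groups we also prove an orthogonality relation for the Whittaker coefficients, which produces globally generic genuine cusp forms at a fixed level.
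No $L$-functions enter the proofs: the continuous and residual spectra are removed by an amplifier built from the centers of the covering Levi subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Metaplectic forms are automorphic forms on a central extension
\[ 1 \to \mu_m \to \wt{G}(\A) \to G(\A) \to 1 \]
which splits over the rational points, and they are called genuine when $\mu_m$ acts by a faithful character.
The double cover of $Sp(2n)$ carries the Siegel-Maass forms of half-integral weight.
The $m$-fold cover of $SL(n)$ over a totally complex field carries the Maass forms which transform by the Kubota symbol.
Over $\Q$, the double cover of $SL(3)$ already has no genuine $K$-type of dimension one, so its forms are necessarily vector-valued.
Our aim is to count the cusp forms on all such groups.

Let $G$ come from an absolutely almost simple, simply connected, isotropic group over a number field, and let $\wt{G}(\A)$ be any of its Brylinski-Deligne covers \cite{BD}.
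Fix a level $K$ and a genuine $K$-type $\tau$ at infinity, let $Y$ be the locally symmetric space of level $K$, and put $d=\dim Y$.
Let $\set{\varphi_j}$ be an orthonormal basis of the $\tau$-isotypic cusp forms of level $K$, with Laplace eigenvalues $t_j^2$.
There is a parity condition on $(K,\tau)$, given in section \ref{sect:Notation}, without which no automorphic forms exist at all.

\begin{thm}
\label{thm:Weyl}
	If $(K,\tau)$ satisfies the parity condition, then for $T \ge 1$,
	\[ N(T) := \#\set{j : t_j \le T} = \frac{(\dim\tau)^2 \vol(Y)}{(4\pi)^{d/2}\,\Gamma\paren{\frac{d}{2}+1}} T^d+O\paren{T^{d-\delta}}, \]
	where $\delta>0$ depends only on $G$ and $m$.
\end{thm}

One factor of $\dim\tau$ disappears if we count vector-valued forms instead of their coordinates.
Thus genuine cusp forms exist at every level and $K$-type allowed by parity, and there are as many of them as there would be on a compact quotient.
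The exponent $\delta$ is small, and we do not compute it.
The degree $m=1$ is permitted, but we do not treat groups with an infinite center.

For linear groups, the problem goes back to Selberg.
Donnelly \cite{Do} proved the upper bound in general, and the asymptotic is due to Miller \cite{Mi} for $SL(3,\Z)$, to M\"uller \cite{Mu} for $SL(n)$, and to Lindenstrauss and Venkatesh \cite{LV} for spherical forms on split adjoint groups; see Maiti \cite{Ma} for other $K$-types on those groups.
Power savings with Hecke operators were obtained for spherical forms by Matz and Templier \cite{MT}, Finis and Matz \cite{FM}, and, for all Chevalley groups, Finis and Lapid \cite{FL}.

For covers, the case of $SL(2)$ is accessible through Selberg's trace formula with a multiplier system \cite{He}.
In higher rank, we have the spectral decomposition of M\oe glin and Waldspurger \cite{MW}, the trace formula of Li \cite{Li1}, and, for two families of groups, the global correspondences of Flicker and Kazhdan \cite{FK} and of Gan and Ichino \cite{GI}.
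We are not aware of a Weyl law in the literature for a cover of degree $m>1$ in rational rank at least two.
There are two obstacles.
M\"uller's method controls the continuous spectrum through the functional equations of the $L$-functions in the constant terms, and these are not available for a general cover, where Whittaker models fail to be unique.
The methods of \cite{LV} and \cite{FL} avoid $L$-functions, but they are built on spherical analysis at infinity, and a non-linear real group has no genuine spherical representations.

Our argument runs
\[ \text{Eisenstein parameters } \Rightarrow \text{ amplifier } \Rightarrow \text{ orthogonality and the Weyl law}. \]
The first step adapts the observation of Lindenstrauss and Venkatesh that the parameters of an Eisenstein series at $p$ and at $\infty$ satisfy a relation.
The center of a Levi subgroup need not lift to the center of its cover, but its $2m$-th powers do, and this is enough.
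The second step adapts the idea of Finis and Lapid to use many primes at once.
We replace spherical inversion by Arthur's multipliers, and we never need a formula for a Plancherel measure.
For this reason the same amplifier applies both to the regular representation and to the space of Whittaker functions.

\section{Some notation for covering groups}
\label{sect:Notation}
Let $F$ be a number field containing the group $\mu_m$ of $m$-th roots of unity, and let $G_0$ be an absolutely almost simple, simply connected, isotropic group over $F$.
We work with $G=\operatorname{Res}_{F/\Q} G_0$, which is almost simple over $\Q$.
Its center is $Z$, its Lie algebra is $\fg$, and $\A=\R\times\A_f$ is the ring of adeles of $\Q$.

A central extension of $G_0$ by $K_2$ gives a cover $\wt{G}(\A)$ with kernel $\mu_m$ \cite[sect. 10]{BD}; a tilde will denote a preimage or a lift to this cover.
The groups $\wt{G}(\Q_v)$ at distinct places commute.
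The cover comes with a splitting over $G(\Q)$, and it splits canonically and compatibly over the adelic points of unipotent radicals \cite[App. I]{MW}.
We regard all of these as subgroups of $\wt{G}(\A)$.
Fix a faithful character $\varepsilon$ of $\mu_m$.
Our automorphic forms transform under $\mu_m$ by $\varepsilon$ and our test functions by $\varepsilon^{-1}$, so the integrals
\[ R(f)\varphi(x) = \int f(g) \varphi(xg)\,dg \]
may be taken over the linear group.
We put $f^*(g)=\overline{f(g^{-1})}$.

The group $G(\R)$ is connected.
Let $K_\infty$ be a maximal compact subgroup, and give $X=G(\R)/K_\infty$ the metric of the Killing form.
The Haar measure on $G(\R)$ is the Riemannian measure on $X$ times the probability measure on $K_\infty$.
Write $X=\prod_j X_j$ with $X_j$ irreducible, corresponding to the non-compact simple ideals $\fg_j$ of $\fg_\R$.
Let $\abs{g}$ and $\abs{g}_j$ be the distances by which $g$ moves the base points of $X$ and $X_j$, and set
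\[ \varrho(g) = \min_j \abs{g}_j. \]

A level is a compact open subgroup $K \subset \wt{G}(\A_f)$ with $K\cap\mu_m=1$.
Let $\Gamma$ be the intersection of $G(\Q)$ with the image of $K$ in $G(\A_f)$.
By strong approximation,
\[ Y := G(\Q)\backslash \wt{G}(\A)/\wt{K}_\infty K = \Gamma\backslash X. \]
We call $p$ \emph{good} if $p\nmid m$, the group and the cover are unramified at $p$, and $K$ has the standard lift $K_p$ of $G(\Z_p)$ as a factor.
All but finitely many primes are good.
Fix a lattice $\fg_\Z\subset\fg$, and for $g\in\wt{G}(\A_f)$ let $\den(g)$ be the least positive integer $n$ such that $n\Ad(g)$ preserves $\fg_\Z\otimes\wh{\Z}$.
By counting lattices, the set $\den(g)\le D$ has volume $O(D^{O(1)})$.

Let $\tau$ be an irreducible representation of $\wt{K}_\infty$ on which $\mu_m$ acts by $\varepsilon$.
We write $\cH$ for the space of $K$-fixed, $\tau$-isotypic vectors in $L^2(G(\Q)\backslash\wt{G}(\A))$, and $\cH_\cusp$ for its cuspidal part.
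Elements of $\cH$ are sections of a bundle of rank $(\dim\tau)^2$ on $Y$.
Its Laplacian $\Delta=\nabla^*\nabla$ differs from minus the Casimir operator by a constant.
The $\varphi_j$ form an orthonormal basis of $\cH_\cusp$ with $\Delta\varphi_j=t_j^2\varphi_j$ and $t_j\ge0$.

Each $z\in Z(\Q)$ is central in $\wt{G}(\A)$, since the commutator with $z$ is a continuous homomorphism $G(\A)\to\mu_m$ which is trivial on the dense subgroup $G(\Q)G(\R)$.
Write $z=z_\infty z_f$ with $z_\infty\in\wt{K}_\infty$ and $z_f\in\wt{G}(\A_f)$, so that $\tau(z_\infty)$ is a scalar.
The \emph{parity condition} is that $\tau(z_\infty)=1$ whenever $z_f\in K$.
If it fails, then $\cH=0$.

Let $\Lambda$ be the cocharacter lattice of a maximal torus of $G$ over $\overline{\Q}$, let $W$ be the absolute Weyl group, and put $\fh=\Lambda\otimes\R$.
Infinitesimal characters are elements $\mu\in\fh_\C^*/W$, and their real and imaginary parts are taken with respect to $\fh^*$.

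The letters $c$ and $\delta$ denote small positive exponents, and $A$ a large one.
They depend only on $G$ and $m$ and may change from line to line.
Implied constants may also depend on the cover, $K$ and $\tau$.

\section{Results}
Put
\[ c_\tau = \frac{(\dim\tau)^2}{(4\pi)^{d/2}\,\Gamma\paren{\frac{d}{2}+1}}. \]
In section \ref{sect:HeckeWeyl}, we prove the Weyl law with a Hecke operator, which is allowed to be ramified.

\begin{thm}
\label{thm:HeckeWeyl}
	Let $f$ be a bi-$K$-invariant test function on $\wt{G}(\A_f)$ supported on $\den(g)\le D$.
	Then for $T\ge1$,
	\begin{align*}
		\sum_{t_j\le T} \ip{R(f)\varphi_j,\varphi_j} ={}& c_\tau \vol\paren{G(\Q)\backslash G(\A)} \, T^d \sum_{z\in Z(\Q)} \tau(z_\infty)^{-1} f(z_f) \\
		& +O\paren{\norm{f}_\infty D^A T^{d-\delta}}.
	\end{align*}
\end{thm}

For a finite set $S$ of good primes, the spherical Hecke algebra at $S$ is commutative \cite[sect. 3.2]{Li1}, and we may take the $\varphi_j$ to be its eigenfunctions.
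Each $\varphi_j$ then gives a point $\pi_{j,S}$ of the genuine spherical unitary dual of $\wt{G}(\Q_S)$, which is a compact space.
In section \ref{sect:WeylLaw}, we deduce Theorem \ref{thm:Weyl} and the following.

\begin{cor}
\label{cor:Plancherel}
	Assume the parity condition.
	As $T\to\infty$, the points $\pi_{j,S}$ with $t_j\le T$ become equidistributed for the spherical Plancherel measure of $\wt{G}(\Q_S)$.
	A closed set which contains no tempered representation contains $O(T^{d-\delta'})$ of these points, where $\delta'>0$ and the implied constant also depend on the set.
\end{cor}

Now suppose $G_0$ is quasi-split.
Let $P_0$ be a Borel subgroup of $G$ with unipotent radical $U$, let $H_0$ be the associated logarithmic height on $G(\A)$, and let $\psi$ be a generic character of $U(\Q)\backslash U(\A)$, a quotient to which we give volume one.
Define
\[ W_j(g) = \int_{U(\Q)\backslash U(\A)} \varphi_j(ug)\overline{\psi(u)}\,du. \]
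At a good prime where $\psi$ is unramified, let $e_p$ be the function supported on $U(\Q_p)\mu_m K_p$ with $e_p(u\zeta k)=\psi(u)\varepsilon(\zeta)$.
Let $S$ be a finite set of places containing all the other places.
A \emph{Whittaker test function} is a continuous, $K$-fixed, $\tau$-isotypic function $f=f_S\otimes\bigotimes_{p\notin S}e_p$ on $\wt{G}(\A)$ which satisfies $f(ug)=\psi(u)f(g)$ and has compact support modulo $U(\A)$.
Inner products with such functions are taken over $U(\A)\backslash G(\A)$.
Section \ref{sect:Whittaker} contains the proof of an asymptotic Kuznetsov formula in which only cusp forms appear:

\begin{thm}
\label{thm:Whittaker}
	Let $V$ be sufficiently large, and let $f$ be a Whittaker test function supported where $\alpha(H_0(g))\ge\log V$ for every simple root $\alpha$.
	Then
	\[ \sum_j \abs{\ip{W_j,f}}^2 = \sum_{z\in Z(\Q)} \ip{f(z\,\cdot),f}+O\paren{\abs{S} V^{-\delta}\norm{f}^2}. \]
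	In particular, if there is a non-zero, $Z(\Q)$-invariant Whittaker test function, then $W_j\ne0$ for infinitely many $j$.
\end{thm}

By polarization, the Fourier coefficients attached to different double cosets of $Z(\Q)U(\A_f)$ and $K$ are asymptotically orthogonal.
For linear groups, relations of this kind are statements about Hecke eigenvalues, as in \cite{Bl} for $GL(3)$.
On a cover, the theorem also applies to the coefficients which the Hecke eigenvalues do not determine.

\section{Background}
\subsection{Test functions at infinity}
\label{sect:Infinity}
The group $\wt{G}(\R)$ lies in Harish-Chandra's class.
Let $\pi$ be an irreducible unitary representation which contains $\tau$.
Write $\mu$ for its infinitesimal character, $e_\tau$ for the projection onto its $\tau$-isotypic part, and $t^2$ for the eigenvalue of $\Delta$ on that part.
By the Langlands classification and the boundedness of matrix coefficients \cite[ch. 5]{Wa},
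\begin{align}
\label{eq:ReMu}
	\Re\mu = O(1), \qquad \norm{\Im\mu} = t+O(1).
\end{align}

Let $h$ be an even Schwartz function whose Fourier transform is supported in $[-r,r]$.
By finite propagation speed \cite{CGT}, there is a smooth test function $F_h$ on $\wt{G}(\R)$, supported on $\abs{g}\le r$, which acts in every genuine unitary representation as $h(\sqrt{\Delta})e_\tau$.
The local Weyl law \cite{Ho} on $X$ gives
\begin{align}
\label{eq:LocalWeyl}
	F_h(1) = \int_0^\infty h(t)\,d\nu(t), \qquad \nu([0,T]) = c_\tau T^d+O(T^{d-1}) \quad (T\ge1),
\end{align}
where $\nu$ is the image under $\pi\mapsto t$ of $\tr\pi(e_\tau)$ times the Plancherel measure.
We fix one real $h_0$ of this kind with $r=\frac12$ and $h_0\ge1$ on $[-1,1]$, and we abbreviate $F_T=F_{h_0(\cdot/T)}$.

We use the multiplier theorem of Arthur \cite[Theorem III.4.2]{Ar} (see also \cite{De}), which does not require the group to be linear.
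Let $\gamma$ be a $W$-invariant distribution on $\fh$ supported in the ball of radius $r'$, and let $\wh{\gamma}(\mu)$ be its value on $e^{\mu(\cdot)}$.
If $F$ is smooth, $\wt{K}_\infty$-finite on both sides and supported on $\abs{g}\le r$, then there is another such function $F'$, supported on $\abs{g}\le r+r'$, with
\begin{align}
\label{eq:Multiplier}
	\pi(F') = \wh{\gamma}(\mu)\,\pi(F)
\end{align}
for every irreducible admissible $\pi$.

\subsection{The Satake transform}
\label{sect:Satake}
Suppose $a,b$ lie in an abelian subgroup of $G(\A)$.
The commutator of their lifts is in $\mu_m$, so $(\tilde a\tilde b)^{2m}=\tilde a^{2m}\tilde b^{2m}$.
Hence
\begin{align}
\label{eq:PowerLift}
	a \mapsto [a] := \tilde a^{2m}
\end{align}
is a homomorphism on any abelian subgroup, independent of the choice of lifts.
It is equivariant for conjugation, and $[a]$ commutes with the lift of every element that commutes with $a$.

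Let $p$ be a good prime at which $G$ splits.
In this subsection, $\mathsf{T}U$ is a Borel subgroup over $\Z_p$, with $\mathsf{T}$ split and modular character $\delta_0$.
The Satake transform
\[ \mathcal{S}h(a) = \delta_0(a)^{1/2}\int_{U(\Q_p)} h(au)\,du \]
is a $*$-isomorphism from the spherical Hecke algebra onto the algebra of $W$-invariant, compactly supported test functions on $Z(\wt{\mathsf{T}}(\Q_p))/\mathsf{T}(\Z_p)$; see \cite{Mc} or \cite[sect. 3.2]{Li1}.
Using $y\mapsto[y(p)]$, we may therefore regard
\[ \cR := \C[\Lambda]^W \]
as a $*$-subalgebra of the Hecke algebra, where $(e^y)^*=e^{-y}$.
The elements of a fixed finite-dimensional subspace of $\cR$ are supported on $\den(g)\le p^{O(1)}$.

An irreducible spherical representation is a subquotient of the principal series attached to a character $\chi$ of $Z(\wt{\mathsf{T}}(\Q_p))$.
The algebra $\cR$ acts on its spherical vector by evaluation at the point
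\[ \sigma_p\in\operatorname{Hom}(\Lambda,\C^\times)/W, \qquad \sigma_p(y) = \chi([y(p)]). \]
If the representation is unitary, then $\sigma_p$ is \emph{Hermitian}, meaning that $h^*(\sigma_p)=\overline{h(\sigma_p)}$ for $h\in\cR$.
If it is tempered, then $\sigma_p$ lies in the compact torus \cite{Li2}.

We need two states on $\cR$,
\begin{align}
\label{eq:States}
	\omega_p(h) = h(1) \qquad\text{and}\qquad \omega_p(h) = \ip{R(h)e_p,e_p},
\end{align}
where in the first, $1$ is the identity of the group.
They are given by unit vectors in $L^2(\wt{G}(\Q_p))$ and $L^2(U(\Q_p)\backslash\wt{G}(\Q_p),\psi)$.
Both representations are tempered, as $U(\Q_p)$ is amenable.
So each $\omega_p$ is integration against a probability measure on the compact torus.

\subsection{The spectral expansion}
\label{sect:Spectral}
The results of \cite{MW} are proved for covering groups.
By \cite[V.3.13 and VI.2]{MW}, the orthogonal complement of the cusp forms in $L^2(G(\Q)\backslash\wt{G}(\A))$ is a direct integral of irreducible unitary representations, each of which is a subquotient of a normalized induced representation
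\begin{align}
\label{eq:Induced}
	\operatorname{Ind}_{\wt{P}(\A)}^{\wt{G}(\A)} \pi_M.
\end{align}
Here $P$ is a proper standard parabolic subgroup with Levi factor $M$, and $\pi_M$ is an irreducible cuspidal representation of $\wt{M}(\A)$, not necessarily unitary.

We also use the basic estimate for cuspidal functions \cite[sect. I.2]{MW}.
There is a $k$ such that, for test functions $F$ supported in a fixed compact subset of $\wt{G}(\R)$,
\begin{align}
\label{eq:Basic}
	\norm{R(F)\varphi}_\infty \ll \norm{F}_{C^k}\norm{\varphi}_2, \qquad \varphi\in\cH_\cusp.
\end{align}

\subsection{Reduction theory}
\label{sect:Reduction}
The space $Y$ is covered by the images of finitely many rational translates of a Siegel set \cite{Bo}.
For $\ell\ge1$, let $Y(\ell)$ be the image of the parts where the split torus coordinate $a$ satisfies $\norm{\log a}\le\ell$.
A Siegel set stays within bounded distance of its split torus.
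So $Y(\ell)$ is covered by the images of $O(\ell^{r_0})$ balls of bounded radius, where $r_0$ is the rational rank, and it lies in the image of the ball $\abs{g}\le\ell+O(1)$.
Also,
\begin{align}
\label{eq:CuspVolume}
	\vol(Y\smallsetminus Y(\ell)) \ll e^{-c\ell}.
\end{align}
In the quasi-split case, there is a $V_0$ such that if $\gamma\in G(\Q)$, and both $g$ and $\gamma g$ satisfy $\alpha(H_0(\cdot))\ge\log V_0$ for all simple $\alpha$, then $\gamma\in P_0(\Q)$.

\subsection{Sublevel sets}
Fix a finite-dimensional space of real-analytic functions on a connected manifold, and a compact set $C$ with non-empty interior.
Then for non-zero $u$ in that space and $\epsilon>0$,
\begin{align}
\label{eq:Sublevel}
	\vol\set{x\in C : \abs{u(x)}\le\epsilon\sup\nolimits_C\abs{u}} \ll \epsilon^c.
\end{align}
Indeed, by compactness there is a $k$ such that at each point of $C$, some derivative of $u$ of order at most $k$ is $\gg\sup_C\abs{u}$, and then van der Corput's sublevel lemma applies.

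\section{The Parameters of the Eisenstein Series}
For each proper standard Levi subgroup $M$, fix a non-trivial cocharacter $y_M$ of its center defined over $\Q$.
Let $\Omega\subset\Lambda\smallsetminus\set{0}$ be the union of the orbits of the $y_M$ under all automorphisms of the root datum.
This set is finite and stable under $W$ and $-1$.

\begin{lem}
\label{lem:Relation}
	There is an integer $q_0$, depending on $K$, with the following property.
	Let $\pi$ be an irreducible subquotient of \eqref{eq:Induced} with a non-zero $K$-fixed vector.
	Then there is an $s\in\C$ such that
	\begin{align}
	\label{eq:Relation}
		s \in 2m\,\mu(\Omega) \qquad\text{and}\qquad p^{-s}\in\sigma_p(\Omega)
	\end{align}
	for every good prime $p\equiv1\pmod{q_0}$ at which $G$ splits.
\end{lem}
\begin{proof}
By \eqref{eq:PowerLift}, $x\mapsto[y_M(x)]$ is a continuous homomorphism from $\A^\times$ to the center of $\wt{M}(\A)$, and it sends $\Q^\times$ into $M(\Q)$.
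The central character of $\pi_M$ therefore pulls back to a character $\chi$ of $\Q^\times\backslash\A^\times$.

Let $J$ be the intersection of the groups $kKk^{-1}$ for $k$ in a compact set of representatives of $\wt{P}(\A_f)\backslash\wt{G}(\A_f)$.
Only finitely many groups occur, so $J$ is open.
A non-zero $K$-fixed vector of \eqref{eq:Induced} is non-zero at a point whose finite part is one of these $k$, so the central character of $\pi_M$ is trivial on its intersection with $J$.
Thus $\chi$ is trivial on an open subgroup of $\wh{\Z}^\times$ which does not depend on $\pi$.
In other words, $\chi$ is $\abs{\cdot}^s$ times a Dirichlet character to a fixed modulus $q_0$.

Normalized induction preserves infinitesimal characters.
Since $[y_M(e^u)]=\exp(2mu\,y_M)$ acts on $\pi_M$ by $e^{su}$ for real $u$, we have $s=2m\,\mu(y_M)$ for some representative of $\mu$.

At a prime as in the statement, $\pi_{M,p}$ is a subquotient of an unramified principal series of $\wt{M}(\Q_p)$, and $\pi_p$ is a subquotient of the principal series of $\wt{G}(\Q_p)$ with the same inducing character.
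The modular character of a Borel subgroup of $M$ is trivial on the center of $M$.
So the inducing character takes the value $\chi_p(p)=p^{-s}$ at $[y_M(p)]$.
\end{proof}

We call the primes of Lemma \ref{lem:Relation} \emph{auxiliary}; they have positive density by Chebotarev's theorem.
Let $\Sigma$ be the space of tuples $(\mu,(\sigma_p))$, where $\mu$ is the infinitesimal character of an irreducible unitary representation containing $\tau$, and $\sigma_p$ is a Hermitian point for each auxiliary $p$.
Let $\Sigma_\Eis$ be the subset where \eqref{eq:Relation} holds for some $s$.
The decomposition into irreducible representations gives a projection-valued measure $\Pi$ on $\Sigma$ acting on $\cH$.
By section \ref{sect:Spectral} and the lemma,
\begin{align}
\label{eq:EisSupport}
	\cH_\cusp^\perp \subset \Pi(\Sigma_\Eis)\cH.
\end{align}

\section{The Amplifier}
\label{sect:Amplifier}
In this section, $\omega_p$ is either of the states \eqref{eq:States}, and all bounds are uniform in $p$.
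For $z\in\C^\times$, define
\[ Q_z = \prod_{y\in\Omega} (e^y-z) \in \cR. \]

\begin{lem}
\label{lem:LowerBound}
	We have $\omega_p(Q_z^*Q_z)\ge\min\set{1,\abs{z}}^{2\abs{\Omega}}$.
\end{lem}
\begin{proof}
Choose a strictly dominant linear form on $\fh$ which is non-zero on $\Omega$.
It is minimized at a unique exponent $-y_0$ of $Q_z$, whose coefficient $b$ is a power of $-z$ of exponent at most $\abs{\Omega}$.
By $W$-invariance, $y_0$ is dominant, and no dominant $y>y_0$ has $-y$ among the exponents.

Recall that for dominant $y,y'$, the set $y(p)^{-1}U(\Q_p)$ meets $G(\Z_p)y'(p)^{-1}G(\Z_p)$ only if $y\le y'$, and that for $y=y'$ the intersection is $y(p)^{-1}U(\Z_p)$.
Let $h$ be the Hecke operator corresponding to $Q_z$.
If $y'$ is maximal among the dominant cocharacters for which $h$ is non-zero over $y'(p)^{-1}$, it follows that $\mathcal{S}h$ is non-zero over $y'(p)^{-1}$.
Hence $h$ vanishes over $y'(p)^{-1}$ for all dominant $y'>2my_0$.
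With $a=[y_0(p)]^{-1}$, the function $u\mapsto h(au)$ is therefore $h(a)$ times the characteristic function of $U(\Z_p)$, and so
\[ \abs{h(a)}^2 = \delta_0(a)^{-1}\abs{b}^2. \]

For the first state, $\omega_p(h^*h)=\norm{h}_2^2\ge\abs{b}^2$, because the double coset of $a$ has volume at least $\delta_0(a)$.
For the second,
\[ R(h)e_p(a^{-1}) = \int_{U(\Q_p)} h(au)\psi(u)\,du = h(a), \]
and the image of $a^{-1}K_p$ in $U(\Q_p)\backslash G(\Q_p)$ has volume $\delta_0(a)$.
\end{proof}

\begin{lem}
\label{lem:LocalAmplifier}
	There are an $\epsilon_0>0$ and a bounded subset $\mathcal{B}$ of a finite-dimensional subspace of $\cR$, both depending only on $G$, with the following property.
	For each auxiliary $p$ and each $z\in\C^\times$, there is an $h=h^*\in\mathcal{B}$ with $\omega_p(h)=0$, such that $h(\sigma)\ge1$ whenever $\sigma$ is Hermitian and
	\begin{align}
	\label{eq:Near}
		\sigma(y) = ze^{w} \quad\text{for some } y\in\Omega,\ \abs{w}\le\epsilon_0.
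	\end{align}
\end{lem}
\begin{proof}
Choose generators $\chi_i$ of the algebra $\cR$, scaled so that $\cN:=\sum_i\chi_i^*\chi_i$ is at most $\frac12$ on the compact torus.
At a Hermitian point, $\cN=\sum_i\abs{\chi_i}^2$.
The Hermitian points with $\cN\le2$ thus form a compact set, on which $C^{-1}\le\abs{\sigma(y)}\le C$ for all $y\in\Omega$, say.
We take $\epsilon_0<\log2$.

If $\abs{z}\notin[\frac{1}{2C},2C]$, then \eqref{eq:Near} forces $\cN(\sigma)>2$, and $h=\cN-\omega_p(\cN)$ will do.

Otherwise, Lemma \ref{lem:LowerBound} gives $\omega_p(Q_z^*Q_z)\ge\kappa$ for a fixed $\kappa>0$.
Moreover, $Q_z$ is a polynomial in the $\chi_i$ of bounded degree with bounded coefficients.
So we may fix $k$ such that $2^{-k}\le\kappa/2$, and $\abs{Q_z}^2\le\cN^k$ at all Hermitian points with $\cN\ge2$.
Put
\[ h_1 = \cN^k-Q_z^*Q_z, \qquad\text{so that}\qquad \omega_p(h_1)\le-\kappa/2. \]
Suppose $\sigma$ is Hermitian and satisfies \eqref{eq:Near}.
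If $\cN(\sigma)\ge2$, then $h_1(\sigma)\ge0$.
If not, one factor of $Q_z(\sigma)$ is $O(\epsilon_0)$ and the others are bounded, so $h_1(\sigma)\ge-\kappa/4$ for $\epsilon_0$ small.
We take $h=\frac{4}{\kappa}\paren{h_1-\omega_p(h_1)}$.
\end{proof}

The number $s$ in \eqref{eq:Relation} can be as large as the spectral parameter, so we localize $\mu$ before choosing the Hecke operators.

\begin{prop}
\label{prop:Amplifier}
	Let $T\ge1$, let $\cP$ be a non-empty set of auxiliary primes $p\le B$, and put $\omega=\bigotimes_{p\in\cP}\omega_p$.
	There are countably many test functions $F_i$ on $\wt{G}(\R)$, and for each $i$ a family of $O(\log^2B)$ Hecke operators $A_{i,l}$ at the primes of $\cP$, such that:
	\begin{enumerate}
	\item[(a)] The $F_i$ are supported in a fixed compact set and act as $\wh{F}_i(\mu)e_\tau$, with $\sum_i|\wh{F}_i(\mu)|^2\ll h_0(t/T)^2$ on $\Sigma$.
	\item[(b)] The $A_{i,l}$ are supported on $\den(g)\ll B^{O(1)}$, and $\omega(A_{i,l}^*A_{i,l})\ll\abs{\cP}$.
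	\item[(c)] At every point of $\Sigma_\Eis$ with $t\le T$, we have $\sum_{i,l}|\wh{F}_i(\mu)|^2\abs{A_{i,l}(\sigma)}^2\gg\abs{\cP}^2$.
	\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda^*\subset\fh^*$ be the dual lattice of $\Lambda$.
By \eqref{eq:ReMu}, every $\mu$ occurring in $\Sigma$ is within a fixed distance $C$ of $\sqrt{-1}\,\Lambda^*$.
Choose $\gamma\in C_c^\infty(\fh)$ with $\abs{\wh{\gamma}(\mu)}\ge1$ for $\norm{\mu}\le C$.
For $i=(\lambda,k)$ with $\lambda\in\sqrt{-1}\,\Lambda^*$ and $1\le k\le\abs{W}$, put
\[ \wh{F}_i(\mu) = h_0(t/T)\sum_{w\in W}\wh{\gamma}(w\mu-\lambda)^k. \]
The sum over $W$ is the transform of a $W$-invariant function whose support is bounded independently of $i$, so $F_i$ is obtained from $F_T$ by \eqref{eq:Multiplier}.
The rapid decay of $\wh{\gamma}$ in vertical strips gives (a).

If $\norm{\mu-\lambda}\le C$, then one of the $\abs{W}$ numbers $\wh{\gamma}(w\mu-\lambda)$ has modulus at least one.
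By Newton's identities, one of their first $\abs{W}$ power sums is $\gg1$.
For the same $\mu$, the set $2m\,\mu(\Omega)$ lies within bounded distance of $2m\,\lambda(\Omega)$.
Cover this region by $O(\log^2B)$ discs of radius $\epsilon_0/\log B$ with centers $s_l$, and set
\[ A_{i,l} = \sum_{p\in\cP} h_{p,l}, \]
where $h_{p,l}$ is given by Lemma \ref{lem:LocalAmplifier} with $z=p^{-s_l}$.
The cross terms in $\omega(A_{i,l}^*A_{i,l})$ vanish because $\omega_p(h_{p,l})=0$.
The diagonal terms are bounded because $\omega_p$ is supported on the compact torus.
This proves (b).
Finally, if \eqref{eq:Relation} holds with $s$ in the disc about $s_l$, then every $\sigma_p$ with $p\in\cP$ satisfies \eqref{eq:Near}, and $A_{i,l}(\sigma)\ge\abs{\cP}$.
\end{proof}

\section{The Whittaker Coefficients}
\label{sect:Whittaker}
Here we prove Theorem \ref{thm:Whittaker}.
For a Whittaker test function $f$, form the Poincar\'e series
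\[ \Theta f(g) = \sum_{\gamma\in U(\Q)\backslash G(\Q)} f(\gamma g). \]
It has compact support and lies in $\cH$.
Unfolding gives $\ip{\varphi_j,\Theta f}=\ip{W_j,f}$, so the sum in the theorem is the squared norm of the cuspidal projection of $\Theta f$.

Suppose $f$ is supported at heights at least $V_0$.
When we unfold one factor of $\norm{\Theta f}^2$, only $\gamma\in P_0(\Q)$ contribute to the other, by section \ref{sect:Reduction}.
The integral over $U(\Q)\backslash U(\A)$ then vanishes unless $\gamma$ fixes $\psi$.
As $\psi$ is generic, this leaves
\begin{align}
\label{eq:PoincareNorm}
	\norm{\Theta f}^2 = \sum_{z\in Z(\Q)}\ip{f(z\,\cdot),f} \ll \norm{f}^2.
\end{align}
By \eqref{eq:EisSupport}, it remains to bound $\norm{\Pi(\Sigma_\Eis)\Theta f}^2$.

Let $B=V^\eta$, and let $\cP$ consist of the auxiliary primes $p\le B$ outside $S$.
We may assume $\abs{S}\le B^{1/2}$, since otherwise \eqref{eq:PoincareNorm} suffices; then $\abs{\cP}\gg B/\log B$.
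Apply Proposition \ref{prop:Amplifier} with the second state in \eqref{eq:States}.
Convolution with $F_i\otimes A_{i,l}$ changes $H_0$ by $O(\log B)$.
So for $\eta$ small, \eqref{eq:PoincareNorm} also applies to $R(F_i\otimes A_{i,l})f$.
As $\Theta$ commutes with right convolution, and $f$ has the factor $e_p$ at each $p\in\cP$,
\begin{align*}
	\abs{\cP}^2\norm{\Pi(\Sigma_\Eis\cap\set{t\le T})\Theta f}^2 &\ll \sum_{i,l}\norm{\Theta R(F_i\otimes A_{i,l})f}^2 \\
	&\ll \sum_{i,l}\omega(A_{i,l}^*A_{i,l})\norm{R(F_i)f}^2 \\
	&\ll \abs{\cP}(\log B)^2\norm{f}^2.
\end{align*}
In the last step we used (a) in the unitary representation $L^2(U(\A)\backslash\wt{G}(\A),\psi)$.
The bound is independent of $T$, and letting $T\to\infty$ gives the asymptotic formula.

For the last assertion, let $f\ne0$ be $Z(\Q)$-invariant.
Translate $f$ in the abelian coordinate of the Iwasawa decomposition of $\wt{G}(\R)$.
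For any $k$ and $V$, this gives $k$ invariant Whittaker test functions with disjoint supports at heights at least $V$, which we scale to have norm one.
By polarization, the Gram matrix of the cuspidal projections of their Poincar\'e series tends to $\abs{Z(\Q)}$ times the identity as $V\to\infty$.
So at least $k$ of the $W_j$ are non-zero.

\section{The Non-central Terms}
On $Y$ itself, the non-central terms of the geometric side do not vanish, and we need two estimates for them.
The first is a weak form, for arbitrary $K$-types, of the decay of spherical functions proved in \cite{DKV,BP,MT}.

\begin{lem}
\label{lem:Decay}
	Let $\pi$ be an irreducible unitary representation of $\wt{G}(\R)$ containing $\tau$, with $t\ge1$.
	For $g$ in a fixed compact set with $\varrho(g)\ge t^{-1/6}$, we have $\tr\paren{\pi(e_\tau)\pi(g)}\ll t^{-c}$.
\end{lem}
\begin{proof}
We may suppose $t$ is large.
By the subrepresentation theorem \cite[3.8.3]{Wa}, $\pi$ embeds infinitesimally in a representation induced from a minimal parabolic subgroup.
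The compact part of the inducing datum occurs in $\tau$, so it lies in a finite set.
By \eqref{eq:ReMu}, the continuous parameter has bounded real part and imaginary part $t'\xi$, with $\norm{\xi}=1$ and $t'=t+O(1)$.
It is enough to bound the matrix coefficients of the $\tau$-isotypic part of the induced representation, and in the compact picture these are
\[ I = \int_{K_\infty} e^{it'\Phi(k)}a(k)\,dk, \qquad \Phi(k) = \xi(H(kg)). \]
Here $H$ is the Iwasawa projection of the linear group $G(\R)$, with $K_\infty$ on the right.
The cover affects only the amplitude $a$, which is bounded in $C^1$.

Let $g$ lie over $K_\infty\exp(H_1)K_\infty$.
Then $H(kg)$ takes all the values $wH_1$, for $w$ in the real Weyl group.
The component of $\xi$ in some factor $\fg_j$ has norm $\gg1$, and the Weyl group of that factor acts irreducibly and non-trivially on its split Cartan subspace.
So the oscillation of $\Phi$ is $\gg\abs{g}_j$, and hence $\sup\abs{\nabla\Phi}\gg\varrho(g)$.

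The coordinates of $H$ are linear combinations of the logarithms of fixed positive polynomials $P_i$ on $G(\R)$, namely squared norms of translates of highest weight vectors.
Thus $\abs{\nabla\Phi}^2\prod_iP_i(kg)^2$ lies in a fixed finite-dimensional space of polynomial functions on the connected group $K_\infty$.
By \eqref{eq:Sublevel}, the set where $\abs{\nabla\Phi}\le2\theta$ has measure $O((\theta/\varrho(g))^c)$.
Remove this set with a smooth function of $\abs{\nabla\Phi}^2/\theta^2$, and integrate by parts once on the rest.
We obtain
\[ I \ll (\theta/\varrho(g))^c+t^{-1}\theta^{-2}, \]
and we take $\theta=t^{-1/3}$.
\end{proof}

\begin{lem}
\label{lem:Displacement}
	Fix $C\ge1$, and let $D,\ell\ge1$ and $0<\rho<1$.
	Consider the $\gamma\in G(\Q)\smallsetminus Z(\Q)$ with $\den(\gamma)\le D$ such that $\abs{g^{-1}\gamma g}\le C$ for some $g\in G(\R)$ with $\abs{g}\le\ell+C$.
	There are $O((De^\ell)^A)$ of them.
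	The set of $g$ in this ball for which one of them satisfies
	\[ \abs{g^{-1}\gamma g}\le C \qquad\text{and}\qquad \varrho(g^{-1}\gamma g)\le\rho \]
	has measure $O((De^\ell)^A\rho^c)$.
\end{lem}
\begin{proof}
The matrix $\Ad(\gamma)$ is rational, with denominator at most $D$ and entries $O(e^{A\ell})$.
Since $\Ad$ has finite kernel, this gives the count.

Fix $\gamma$ and $j$, and let $\Ad_j$ be the action on $\fg_j$.
The kernel of $\Ad(\gamma)-1$ is a proper rational subspace of $\fg$, while the Galois conjugates of $\fg_j$ span $\fg$.
Therefore $\Ad_j(\gamma)\ne1$.
The projection onto $\fg_j$ is defined over a fixed number field, so Liouville's inequality gives $\norm{\Ad_j(\gamma)-1}\gg(De^\ell)^{-A}$.

Cover the ball by $O(e^{A\ell})$ translates $g_0C_0$ of a fixed compact neighborhood $C_0$ of the identity.
If $g_0C_0$ meets the set in question for this $\gamma$, then $\gamma'=g_0^{-1}\gamma g_0$ lies in a fixed compact set, and $\norm{\Ad_j(\gamma')-1}\gg(De^\ell)^{-A}$ with a larger $A$.
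The function
\[ u(b) = \norm{\Ad_j(b^{-1}\gamma'b)}_{\mathrm{HS}}^2-\dim\fg_j \]
belongs to a fixed finite-dimensional space of polynomials on $G(\R)$.
By the Cartan decomposition, $u(b)\asymp\abs{b^{-1}\gamma'b}_j^2$ on $C_0$.
The adjoint group of $\fg_j$ acts faithfully on $X_j$, no non-trivial isometry fixes an open set, and no non-zero Killing field vanishes on one.
By compactness,
\[ \sup\nolimits_{C_0}u \gg \norm{\Ad_j(\gamma')-1}^2. \]
Now apply \eqref{eq:Sublevel}, and sum over $g_0$, $j$ and $\gamma$.
\end{proof}

\section{The Mass in the Cusps}
In Theorem \ref{thm:HeckeWeyl}, the operator $R(f)$ factors through the projection onto the $K$-fixed vectors, so we are free to shrink $K$.
In this section and the next, we assume $\Gamma$ is torsion-free and $K$ has volume one.
For measurable $E\subset Y$, define positive measures on $\Sigma$ by
\[ m_E(\cdot) = \norm{1_E\,\Pi(\cdot)}_{\mathrm{HS}}^2, \qquad m_E^\cusp(\cdot) = \norm{1_E\,\Pi(\cdot)\,\Pi_\cusp}_{\mathrm{HS}}^2, \]
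where $\Pi_\cusp$ is the projection onto $\cH_\cusp$.
If a test function $F$ on $\wt{G}(\A)$ acts by a function $\wh{F}$ on $\Sigma$, and by zero on the complement of $\cH$, then computing with its kernel gives
\begin{align}
\label{eq:Pretrace}
	\int_\Sigma|\wh{F}|^2\,dm_E = \int_E\sum_{\gamma\in G(\Q)}(F*F^*)(x^{-1}\gamma x)\,dx.
\end{align}
The following is a quantitative version, for covers, of Donnelly's upper bound \cite{Do}.

\begin{prop}
\label{prop:Cusps}
	For $T\ge2$ and $E\subset Y(\ell)$,
	\begin{align}
	\label{eq:TotalMass}
		m_E(t\le T) \ll T^d\paren{\vol(E)+T^{-1}\ell^{r_0}}.
	\end{align}
	For every measurable $E\subset Y$,
	\begin{align}
	\label{eq:CuspMass}
		m_E^\cusp(t\le T) \ll T^d\paren{\vol(E)+T^{-1/2}}.
	\end{align}
\end{prop}
\begin{proof}
Let $n_r(x)$ be the number of $\gamma\in\Gamma$ which move a given lift of $x$ to $X$ by at most $r$.
The function $F_T*F_T^*$ is supported on $\abs{g}\le1/T$.
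It is bounded by its value at $1$, which is $O(T^d)$ by \eqref{eq:LocalWeyl}.
So \eqref{eq:Pretrace} gives
\[ m_E(t\le T) \ll T^d\int_E n_{1/T}(x)\,dx. \]

Let $\mathcal{G}$ be the symmetric set counted by $n_r(x)$, with $r\le1$.
If $\mathcal{G}\ne\set{1}$, it generates an infinite group, so there is an element $\gamma_i$ of word length $3i$ for each $i\ge0$.
The sets $\gamma_i\mathcal{G}$ are disjoint, and they are counted by $n_1(x)$ as long as $(3i+1)r\le1$.
Hence
\[ n_r(x) \le 1+O(r\,n_1(x)). \]
A point $x$ in the image of a ball in $X$ has at least $n_1(x)$ preimages in the concentric ball whose radius is larger by one.
So the integral of $n_1$ over the image of a ball of bounded radius is $O(1)$, and its integral over $Y(\ell)$ is $O(\ell^{r_0})$.
This proves \eqref{eq:TotalMass}.

By \eqref{eq:LocalWeyl} and Sobolev's inequality, $\norm{F_T}_{C^k}$ is bounded by a power of $T$.
Then \eqref{eq:Basic} and Bessel's inequality show that $\sum_{t_j\le T}\abs{\varphi_j(x)}^2$ is bounded by a power of $T$, uniformly in $x$.
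Take $\ell$ to be a large multiple of $\log T$.
By \eqref{eq:CuspVolume}, the part of $E$ outside $Y(\ell)$ contributes $O(1)$ to \eqref{eq:CuspMass}, and \eqref{eq:TotalMass} handles the rest.
\end{proof}

\section{The Weyl Law with Hecke Operators}
\label{sect:HeckeWeyl}
We turn to Theorem \ref{thm:HeckeWeyl}, with $\norm{f}_\infty=1$ and $T$ large.
Let $\eta>0$ be small.
We have $\norm{R(f)}\le\norm{f}_1\ll D^A$, and $N(T)\ll T^d$ by \eqref{eq:CuspMass}.
So the theorem is trivial for $D>T^\eta$, and we assume $D\le T^\eta$.

\subsection{The non-cuspidal spectrum}
Apply Proposition \ref{prop:Amplifier} with $2T$ in place of $T$, with the first state in \eqref{eq:States}, and with $\cP$ the set of all auxiliary primes up to $B=T^\eta$.
The functions $f$ and $A_{i,l}*A_{i,l}^*$ are supported on $\den(g)\le T^{A\eta}$.
Use this denominator in Lemma \ref{lem:Displacement}, together with $\ell=\eta\log T$, $\rho=T^{-1/7}$, and a constant $C$ large enough for section \ref{sect:Reduction} and for the supports of the $F_i*F_i^*$.
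Let $E$ be $Y(\ell)$ with the image of the exceptional set of that lemma removed.
For $\eta$ small, \eqref{eq:CuspVolume} and the lemma give
\begin{align}
\label{eq:GoodSet}
	\vol(Y\smallsetminus E) \ll T^{-\delta}.
\end{align}
We claim that
\begin{align}
\label{eq:EisMass}
	m_E\paren{\Sigma_\Eis\cap\set{t\le2T}} \ll T^{d-\delta}.
\end{align}

Represent each point of $E$ by some $g\in G(\R)$ with $\abs{g}\le\ell+C$.
We have
\[ \norm{A_{i,l}*A_{i,l}^*}_\infty \le \norm{A_{i,l}}_2^2 \ll \abs{\cP} \]
by (b).
So by (c) and \eqref{eq:Pretrace}, the left side of \eqref{eq:EisMass} is
\[ \ll \frac{\log^2T}{\abs{\cP}} \int_E \sum_{\den(\gamma)\le T^{A\eta}} \sum_i \abs{(F_i*F_i^*)(g^{-1}\gamma g)}\,dg. \]
The Plancherel formula for $\wt{G}(\R)$ and (a) give, for every $g'$,
\[ \sum_i\abs{(F_i*F_i^*)(g')} \ll \int h_0\paren{\frac{t}{2T}}^2\abs{\tr\paren{\pi(e_\tau)\pi(g')}}\,d\pi. \]
This is always $O(T^d)$ by \eqref{eq:LocalWeyl}, and we use that bound for the finitely many central $\gamma$.

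There are $O(T^{A\eta})$ non-central $\gamma$ which contribute, and by the choice of $E$, they satisfy $\varrho(g^{-1}\gamma g)>T^{-1/7}$.
For such a term, the range $t\le T^{6/7}$ gives $O(T^{6d/7})$, and in the remaining range Lemma \ref{lem:Decay} applies.
So each of them is $O(T^{d-c})$.
In total, the left side of \eqref{eq:EisMass} is
\[ \ll T^{-\eta}(\log T)^3\paren{T^d+T^{d-c+A\eta}}, \]
which proves the claim for $\eta$ small.

\subsection{The smoothed trace}
Let $\beta\ge0$ be an even Schwartz function of integral one whose Fourier transform is supported in $[-1,1]$.
Let $h_T$ be the convolution of the characteristic function of $[-T,T]$ with $T^{-1/2}\beta(T^{-1/2}\,\cdot)$.
Then $0\le h_T\le1$, and for $t\ge0$ and every $k$,
\begin{align}
\label{eq:Smoothing}
	h_T(t)-1_{t\le T} \ll_k \paren{1+T^{-1/2}\abs{t-T}}^{-k}.
\end{align}
The function $F_{h_T}$ is supported on $\abs{g}\le T^{-1/2}$, and $F_{h_T}(1)=c_\tau T^d+O(T^{d-1/2})$ by \eqref{eq:LocalWeyl}.

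Put $L=h_T(\sqrt{\Delta})R(f)$.
Splitting the trace according to $E$ and its complement $E'$,
\[ \tr(L\Pi_\cusp) = \tr(1_EL1_E)-\tr\paren{1_EL(1-\Pi_\cusp)1_E}+\tr\paren{1_{E'}L\Pi_\cusp1_{E'}}. \]
The operators $R(f)$, $\Pi_\cusp$ and $h_T(\sqrt{\Delta})^{1/2}$ commute.
Writing each term as $R(f)$ between two Hilbert-Schmidt operators, and using \eqref{eq:EisSupport}, we see that the last two terms together are at most
\[ \norm{R(f)}\paren{\int_{\Sigma_\Eis}h_T\,dm_E+\int_\Sigma h_T\,dm_{E'}^\cusp} \ll D^AT^{d-\delta}. \]
Here the range $t>2T$ is negligible by \eqref{eq:Smoothing} and Proposition \ref{prop:Cusps}, and the rest is bounded by \eqref{eq:EisMass}, \eqref{eq:CuspMass} and \eqref{eq:GoodSet}.

The first term is the integral over $E$ of $\sum_\gamma(F_{h_T}\otimes f)(x^{-1}\gamma x)$.
As $T^{-1/2}<T^{-1/7}$, only central $\gamma$ contribute, and $F_{h_T}(z_\infty)=\tau(z_\infty)^{-1}F_{h_T}(1)$.
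Using \eqref{eq:GoodSet} once more,
\begin{equation}
\label{eq:SmoothWeyl}
\begin{aligned}
	\sum_jh_T(t_j)\ip{R(f)\varphi_j,\varphi_j} ={}& c_\tau\vol(Y)\,T^d\sum_{z\in Z(\Q)}\tau(z_\infty)^{-1}f(z_f) \\
	&+O\paren{D^AT^{d-\delta}}.
\end{aligned}
\end{equation}
With our present normalization, $\vol(Y)=\vol(G(\Q)\backslash G(\A))$.

\subsection{The sharp cut-off}
Apply \eqref{eq:SmoothWeyl} with $f$ the unit of the Hecke algebra at the two points $T\pm2T^{2/3}$, and subtract.
By \eqref{eq:Smoothing} and \eqref{eq:CuspMass}, the number of $j$ with $\abs{t_j-T}\le T^{2/3}$ is $O(T^{d-\delta})$.
Replacing $h_T$ by the sharp cut-off in \eqref{eq:SmoothWeyl} therefore costs $O(\norm{R(f)}T^{d-\delta})$, and Theorem \ref{thm:HeckeWeyl} follows.

\section{The Weyl Law}
\label{sect:WeylLaw}
We return to an arbitrary level $K$, of volume one, and assume the parity condition.
Take $f$ in Theorem \ref{thm:HeckeWeyl} to be the unit of the Hecke algebra.
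The sum over $z$ is then $\abs{\Gamma\cap Z(\Q)}$.
The proof of Lemma \ref{lem:Displacement} shows that $\Gamma\cap Z(\Q)$ is the kernel of the action of $\Gamma$ on $X$, so
\[ \abs{\Gamma\cap Z(\Q)}\vol\paren{G(\Q)\backslash G(\A)} = \vol(Y). \]
This proves Theorem \ref{thm:Weyl}.

For Corollary \ref{cor:Plancherel}, let $h$ belong to the spherical Hecke algebra at $S$, and take $f$ to be $h$ times the unit away from $S$.
Since $Z(\Q)\subset G(\Z_p)$ at the good primes, the sum over $z$ is $h(1)\abs{\Gamma\cap Z(\Q)}$.
Writing $\wh{h}$ for the eigenvalue of $h$, we obtain, for $h$ supported on $\den(g)\le D$,
\begin{align}
\label{eq:Average}
	\frac{1}{N(T)}\sum_{t_j\le T}\wh{h}(\pi_{j,S}) = h(1)+O\paren{\norm{h}_\infty D^AT^{-\delta}}
\end{align}
when $T$ is large.
The value $h(1)$ is the integral of $\wh{h}$ against the Plancherel measure.
The functions $\wh{h}$ form a self-adjoint algebra which separates the points of the spherical unitary dual, so the Stone-Weierstrass theorem gives the equidistribution.

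Given a closed set without tempered points, the same theorem provides an $h=h^*$ with $\wh{h}\ge1$ on that set and $|\wh{h}|\le\frac12$ on the tempered spectrum.
Apply \eqref{eq:Average} to the convolution power $h^{2k}$, whose eigenvalues are non-negative.
The proportion of the $\pi_{j,S}$ which lie in the set is at most $4^{-k}+O(C^kT^{-\delta})$ for some $C=C(h)$.
Taking $k$ to be a small multiple of $\log T$ completes the proof.

\end{document}
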